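\documentclass[11pt, oneside]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{deft}[teor]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[teor]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\textup{vol}}
\newcommand{\dr}{\textup{dr}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\Homeo}{\textup{Homeo}}
\newcommand{\upL}{\textup{L}}
\newcommand{\upI}{\textup{I}}

\title[Drift of cocycles and actions of Kazhdan groups]{Drift of Zimmer's cocycles and isometric actions of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

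\begin{document}

\begin{abstract}
In analogy with the volume of measurable cocycles, we study the drift of the derivative cocycle of a $C^1$ action of a Kazhdan group on a closed connected manifold. We show that the drift with respect to any stationary measure is bounded below by an explicit positive constant, unless the action factors through a compact Lie group. In particular, a smooth action which preserves a probability measure and a measurable Riemannian metric preserves a smooth Riemannian metric. This solves, for all Kazhdan groups, the regularity problem which lies at the origin of Zimmer's program.

As a consequence we obtain the volume-preserving part of Zimmer's conjecture, in the whole conjectured range of dimensions, for lattices in linear semisimple groups with higher rank factors. The volume may be replaced by any invariant probability measure, and finiteness holds in class $C^1$.

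In dimension two the drift of an invariant measure always vanishes. Hence a Kazhdan group of $C^1$ diffeomorphisms of a closed surface which preserves a probability measure is finite.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}

Let a higher rank lattice $\Gamma$ act on a closed manifold $M$, preserving a volume form. If the dimension of $M$ is small, Zimmer's superrigidity theorem~\cite{zimmer:libro} shows that the derivative cocycle is cohomologous to a cocycle with values in a compact group. In other words, $\Gamma$ preserves a Riemannian metric which is only \emph{measurable}. Zimmer conjectured that such an action preserves a smooth metric~\cite{zimmer:icm}. This raises the general problem of whether a measurable invariant metric can be replaced by a smooth one when the acting group has Kazhdan's property (T). We refer to Fisher~\cite{fisher:survey} for the history of the subject.

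Zimmer obtained a smooth metric in the presence of an additional invariant geometric structure~\cite{zimmer:kazhdan, zimmer:distal}. Without such a structure he proved that the action has discrete spectrum~\cite{zimmer:spectrum}, a fact used by Fisher and Silberman~\cite{FS} to construct groups with no volume-preserving actions. Fisher and Margulis~\cite{FM:almost} showed that small perturbations of isometric actions of Kazhdan groups remain isometric.

The breakthrough of Brown, Fisher and Hurtado~\cite{BFH1, BFH2, BFH3} on Zimmer's conjecture avoids the regularity problem. They use homogeneous dynamics to prove that derivatives grow subexponentially at every point, and then apply strong property (T). Their argument works in a range of dimensions determined by the restricted root system. This is the conjectured range for $\textup{SL}(k,\R)$ and $\textup{Sp}(2k,\R)$, but not in general. An, Brown and Zhang~\cite{ABZ} enlarged it for many non-split groups, while Brown, Damjanovi\'c and Zhang~\cite{BDZ} treated $C^1$ actions in dimensions bounded by the real rank. To our knowledge the conjectured range has remained out of reach for groups such as $\SO(2,q)$ with $q$ large, and the regularity problem has remained open.

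For a general Kazhdan group there is no ambient Lie group, and little is known even on surfaces. Navas~\cite{navas} proved finiteness for $C^2$ actions on the circle. The finiteness theorems of Polterovich~\cite{polterovich} and of Franks and Handel~\cite{FH} for measure-preserving actions on surfaces rely on distorted elements, which are absent for instance from hyperbolic Kazhdan groups.

Our argument has a parallel in the work of Moraschini and Savini~\cite{MS}, which builds on that of Bader, Furman and Sauer~\cite{BFS}. They attach a number to a measurable cocycle by pulling back a geometric function of tuples of points and integrating over the probability space. The number depends only on the cohomology class. A transfer map onto invariant functions gives an inequality for it, and in the extremal case it forces a measurable equivariant map to consist of isometries. Here we consider the derivative cocycle. The volume of simplices corresponds to the distance in the space of scalar products, and the transfer map to the projection onto invariant vectors, which property (T) controls. Bounded cohomology will not be needed.

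\subsection{Drift of measurable cocycles}

Throughout the paper $\Gamma$ is a discrete Kazhdan group and $m$ is a symmetric probability measure on $\Gamma$ whose support $S$ is finite, generates $\Gamma$ and contains the identity. We fix $\lambda=\lambda(\Gamma,m)\in(0,1)$ such that $m$ acts with norm at most $\lambda$ in every unitary representation without non-zero invariant vectors. Manifolds are smooth, closed, connected and of positive dimension.

Suppose that $\Gamma$ acts on an $n$-manifold $M$ by $C^1$ diffeomorphisms, with derivative cocycle $\sigma$. A Borel probability measure $\nu$ on $M$ is \emph{stationary} if $\sum_s m(s)s_*\nu=\nu$. Stationary measures always exist, and invariant measures are stationary. The \emph{drift} $\dr(\sigma,\nu)$ is the average speed at which a random walk with law $m$ distorts a Riemannian metric at $\nu$-typical points (Definition~\ref{def:drift}). Our main result shows that the drift of one measure, however small its support, controls the action on the whole manifold.

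\begin{teor}\label{teor:main}
Let $\Gamma$ be a Kazhdan group acting by $C^1$ diffeomorphisms on a closed connected $n$-manifold $M$. Suppose that some stationary measure $\nu$ satisfies
\[
\dr(\sigma,\nu)<\frac{\log(1/\lambda)}{4n^2}\ .
\]
Then the following hold.
\begin{enumerate}
\item The closure of the image of $\Gamma$ in $\Homeo(M)$ is a compact Lie group.
\item If the action is of class $C^{r+2}$, with $r\in\{0,1,\ldots,\infty\}$, then it preserves a Riemannian metric of class $C^r$.
\end{enumerate}
\end{teor}

The drift is constant on cohomology classes, so it vanishes when there is a measurable invariant metric. This solves the regularity problem, with no assumption on the invariant measure.

\begin{cor}\label{cor:metric}
Let a Kazhdan group act by $C^1$ diffeomorphisms on a closed connected manifold. If it preserves a Borel probability measure $\nu$ and a measurable Riemannian metric defined $\nu$-almost everywhere, then the conclusions of Theorem~\ref{teor:main} hold. In particular, if the action is smooth, it preserves a smooth Riemannian metric.
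\end{cor}

Let us outline the proof. The frame bundle of $M$ has a natural infinite measure which is preserved by all diffeomorphisms. Small drift produces a square-integrable invariant function on this bundle. The heart of the paper is then the following integrability statement.

\begin{prop}\label{prop:moments}
Let a Kazhdan group act by $C^1$ diffeomorphisms on a closed connected Riemannian manifold $(M,g_0)$. Suppose that there is a non-zero square-integrable invariant function on the frame bundle. Then there are an invariant measurable metric $g$ and a function $u\geq0$, defined almost everywhere for the volume of $g_0$, such that
\[
e^{-2u}g_0\leq g\leq e^{2u}g_0 \qquad\text{and}\qquad \int_M e^{qu}\,d\vol<\infty \quad\text{for every } q>0\ .
\]
\end{prop}

A direct use of the spectral gap can only give small exponents $q$, of the size of the gap divided by the distortion of the generators. We improve this ratio by taking many steps of the random walk at once. Starting from a good point, most long words distort a small ball very little compared with the rate at which they mix. The ball is still large enough to be mixed, so it is usually carried close to another good point. Hence \emph{every} point near the good set returns near it with definite probability and small distortion. This gives any prescribed $q$ on an open set. Morrey's inequality and the connectedness of $M$ then show that finitely many translates of that set cover $M$.

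\subsection{Vanishing drift and Zimmer's conjecture}

Let $G$ be a semisimple Lie group with Lie algebra $\mathfrak g$. Denote by $n(G)$ the least dimension of a non-trivial real representation of $\mathfrak g$. Denote by $d(G)$ the least positive dimension of a homogeneous space of a compact Lie group whose complexified Lie algebra is a simple factor of $\mathfrak g\otimes\mathbb C$. The volume-preserving part of Zimmer's conjecture, as formulated in~\cite{BFH1}, predicts that smooth volume-preserving actions of higher rank lattices are isometric in dimension less than $n(G)$, and finite in dimension less than $\min\{n(G),d(G)\}$.

\begin{teor}\label{teor:zimmer}
Let $G$ be a connected linear semisimple Lie group whose simple factors have real rank at least $2$, and let $\Gamma<G$ be a lattice. Let $\Gamma$ act by $C^1$ diffeomorphisms on a closed connected manifold $M$, preserving a Borel probability measure.
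\begin{enumerate}
\item If $\dim M<n(G)$ and the action is smooth, then it preserves a smooth Riemannian metric.
\item If $\dim M<\min\{n(G),d(G)\}$, then the action factors through a finite group.
\end{enumerate}
\end{teor}

For instance, if $G=\SO^\circ(2,q)$ with $q\geq5$, we get finiteness up to dimension $q$. This is optimal, since suitable lattices of $G$ act on the sphere of dimension $q+1$ through a Galois conjugate. We do not prove the part of Zimmer's conjecture which concerns actions without invariant measure.

\subsection{Kazhdan groups acting on surfaces}

In dimension two, property (T) alone forces the drift of an invariant measure to vanish. We deduce the following result, which settles in particular the case of area-preserving actions.

\begin{teor}\label{teor:surfaces}
Let a Kazhdan group act by $C^1$ diffeomorphisms on a closed connected surface, preserving a Borel probability measure. Then the action factors through a finite group.
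\end{teor}

The action of $\textup{SL}(3,\mathbb Z)$ on the $2$-sphere shows that the invariant measure is needed. Its action on the $3$-torus shows that the statement fails in dimension three.

\subsection*{Plan of the paper}

Section~\ref{sec:cocycles} fixes the notation for cocycles and measurable metrics. In Section~\ref{sec:T} we introduce the transfer map and construct an invariant metric with a uniform first moment. Section~\ref{sec:lemmas} contains two lemmas on random walks. In Section~\ref{sec:drift} we define the drift and prove Proposition~\ref{prop:moments}, Theorem~\ref{teor:main} and Corollary~\ref{cor:metric}. Theorems~\ref{teor:zimmer} and~\ref{teor:surfaces} are proved in Sections~\ref{sec:lattices} and~\ref{sec:surfaces}.

\section{Zimmer's cocycles and measurable metrics}\label{sec:cocycles}

Set $H=\GL(n,\R)$ and $Y=H/\textup{O}(n)$, with base point $o$. We identify $ho\in Y$ with the scalar product for which the columns of $h$ are orthonormal. The space $Y$ is a simply connected symmetric space of non-positive curvature. We normalize its distance so that
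\[
|h|:=d_Y(o,ho)=\Big(\sum_{i=1}^n(\log s_i)^2\Big)^{1/2}\ ,
\]
where $s_1,\ldots,s_n$ are the singular values of $h$. Then
\[
|h_1h_2|\leq|h_1|+|h_2|\ ,\quad |h^{-1}|=|h|\ ,\quad \|h^{\pm1}\|\leq e^{|h|}\ ,\quad |\det h|^{\pm1}\leq e^{n|h|}\ .
\]

\begin{deft}
Let $\Gamma$ act on a standard Borel probability space $(X,\nu)$, preserving the class of $\nu$. A \emph{cocycle} is a measurable map $\sigma\colon\Gamma\times X\to H$ such that $\sigma(\gamma_1\gamma_2,x)=\sigma(\gamma_1,\gamma_2x)\sigma(\gamma_2,x)$ almost everywhere. It is \emph{bounded} if $|\sigma(s,\cdot)|$ is essentially bounded for each $s\in S$. The cocycles \emph{cohomologous} to $\sigma$ are those of the form $\sigma^f(\gamma,x)=f(\gamma x)^{-1}\sigma(\gamma,x)f(x)$, with $f\colon X\to H$ measurable. A measurable map $\phi\colon X\to Y$ is \emph{equivariant} if $\phi(\gamma x)=\sigma(\gamma,x)\phi(x)$ almost everywhere.
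\end{deft}

Writing $\phi(x)=f(x)o$, we see that an equivariant map exists exactly when $\sigma$ is cohomologous to a cocycle with values in $\textup{O}(n)$.

Now let $\Gamma$ act on $M$ by $C^1$ diffeomorphisms. Fix a smooth metric $g_0$ of total volume one, with distance $d$, open balls $B(x,t)$ and volume $\vol$. There is $c_0>0$ such that
\begin{equation}\label{eq:balls}
\vol\, B(x,t)\geq c_0t^n\qquad (x\in M,\ 0<t\leq1)\ .
\end{equation}
The \emph{derivative cocycle} $\sigma(\gamma,x)$ is the matrix of $D_x\gamma$ in a fixed Borel field of orthonormal frames. We put
\[
\tau(\gamma,x)=|\sigma(\gamma,x)|\ ,\qquad J(\gamma,x)=|\det\sigma(\gamma,x)|\ .
\]
These functions do not depend on the frames and are continuous in $x$. We choose $L\geq1$ such that $\tau(s,x)\leq L$ for all $s\in S$ and $x\in M$.

An equivariant map $\phi$ defined on an invariant Borel subset of $M$ is the same thing as an invariant measurable metric $g$ on that subset. The function $u(x)=d_Y(o,\phi(x))$ satisfies $e^{-2u}g_0\leq g\leq e^{2u}g_0$. The triangle with vertices $o$, $\sigma(\gamma,x)o$ and $\phi(\gamma x)$ gives
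\begin{equation}\label{eq:triangle}
|u(\gamma x)-u(x)|\leq\tau(\gamma,x)\leq u(x)+u(\gamma x)\ .
\end{equation}

\section{Property (T) and first results}\label{sec:T}

\subsection{The averaging operator}

Let $\pi$ be a unitary or orthogonal representation of $\Gamma$. We write $P=\sum_sm(s)\pi(s)$, and we denote by $\Pi$ the orthogonal projection onto the invariant vectors. The existence of the constant $\lambda<1$ is a standard form of property (T), see~\cite{BHV}. It gives
\begin{equation}\label{eq:gap}
\|P^k\xi-\Pi\xi\|\leq\lambda^k\|\xi\|\ .
\end{equation}
Since $\|\xi-\Pi\xi\|\leq\|\xi-P\xi\|+\lambda\|\xi-\Pi\xi\|$, we also have
\begin{equation}\label{eq:poincare}
\|\xi-\Pi\xi\|\leq\frac1{1-\lambda}\,\max_{s\in S}\|\pi(s)\xi-\xi\|\ .
\end{equation}
We set $C_0=L/(1-\lambda)$.

If $\pi$ comes from a measure-preserving action, then $P^k\xi(x)=\sum_\gamma m^k(\gamma)\xi(\gamma x)$, where $m^k$ is the $k$-th convolution power of $m$. In this case $P^k\xi\to\Pi\xi$ almost everywhere, because the right-hand side of~\eqref{eq:gap} is summable.

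\subsection{The frame bundle}

We identify the frame bundle of $M$ with $M\times H$, where $\Gamma$ acts by $\gamma(x,h)=(\gamma x,\sigma(\gamma,x)h)$. Let $\kappa$ be the measure on $H$ with density $|\det h|^{-n-1}$ with respect to Lebesgue measure on matrices. We have $\kappa(hE)=|\det h|^{-1}\kappa(E)$ for Borel sets $E$, so $\vol\otimes\kappa$ is $\Gamma$-invariant.

The set $H_a=\{h:|h|\leq a\}$ consists of matrices whose entries are bounded by $e^a$. Therefore
\begin{equation}\label{eq:kappa}
\kappa(H_a)\leq(2e^a)^{n^2}e^{n(n+1)a}\leq2^{n^2}e^{3n^2a}\ .
\end{equation}

Suppose that $\upL^2(M\times H)$ has non-zero invariant vectors, and let $(\xi_i)$ be an orthonormal basis of the space of these vectors. Let $\xi$ be the unit vector proportional to $\sum_i2^{-i}|\xi_i|$. Then $\xi^2\cdot(\vol\otimes\kappa)$ is an invariant probability measure. Its projection $\mu$ to $M$ is invariant and absolutely continuous. Let $A$ be the set where the density of $\mu$ is positive. After discarding a null set, $A$ is an invariant Borel set. By construction:
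\begin{itemize}
\item $\mu$ is equivalent to the restriction of $\vol$ to $A$;
\item every invariant vector vanishes almost everywhere on $(M\setminus A)\times H$.
\end{itemize}
If there are no non-zero invariant vectors, we put $A=\emptyset$.

\subsection{The transfer map}

\begin{deft}
The \emph{transfer} of a Borel function $f\colon M\to[0,\infty]$ is the function $\upI(f)$ which vanishes outside $A$, and which on $A$ is the $\mu$-conditional expectation of $f$ with respect to the invariant sets.
\end{deft}

We have $\upI(f\circ\gamma)=\upI(f)$ for every $\gamma\in\Gamma$, and on $\upL^2(A,\mu)$ the transfer agrees with $\Pi$. The measure $\mu$ need not be ergodic. The next lemma provides an invariant metric which is equally well controlled on all ergodic components.

\begin{lem}\label{lem:first:moment}
If $A\neq\emptyset$, there is an equivariant map $\phi\colon A\to Y$ such that $u=d_Y(o,\phi)$ satisfies $\upI(u)\leq C_0$ almost everywhere.
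\end{lem}

\begin{proof}
We first find some equivariant map. Disintegrate $\xi^2\cdot(\vol\otimes\kappa)$ over $\mu$ and project to $Y$. This gives probability measures $\theta_x$ on $Y$ with $\theta_{\gamma x}=\sigma(\gamma,x)_*\theta_x$. Let $R(x)$ be the least integer such that some open ball of radius $R(x)$ has $\theta_x$-measure greater than $1/2$. The centres of all such balls form a non-empty open set of diameter at most $2R(x)$. The barycentre $\phi_0(x)$ of the Riemannian volume on this set is measurable and equivariant.

Next we show that $v=d_Y(o,\phi_0)$ is square-integrable on each of the invariant sets
\[
A_j=\{\upI(\one_{\{v\leq j\}})\geq1/2\}\ ,
\]
which increase to $A$ up to a null set. Put $v_t=\min\{v,t\}$. By~\eqref{eq:triangle} and~\eqref{eq:poincare} we have $\|v_t-\upI(v_t)\|_{\upL^2(\mu)}\leq C_0$. Thus
\[
\int_{A_j}\upI(v_t)^2\,d\mu\leq2\int_{A_j\cap\{v\leq j\}}\upI(v_t)^2\,d\mu\leq2(j+C_0)^2\ .
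\]
So the functions $v_t$ are bounded in $\upL^2(A_j,\mu)$, and we let $t\to\infty$.

It now suffices to construct $\phi$ on an invariant set $A'$ on which $v$ is square-integrable, since $A$ is a countable disjoint union of such sets. The square-integrable maps $A'\to Y$ form a complete $\textup{CAT}(0)$ space, in which the equivariant maps form a non-empty closed convex subset. Let $\phi$ be the point of this subset which is closest to the constant map $o$.

The group $\Gamma$ acts orthogonally, through $\sigma$, on the square-integrable sections of $\phi^*TY$. Consider the section $V(x)=\exp^{-1}_{\phi(x)}(o)$, whose length is $u(x)$. If $W$ is an invariant section, the maps $\exp_\phi(tW)$ are equivariant. Minimality and the first variation formula give
\[
0=\frac{d}{dt}\Big|_{t=0}\int_{A'}d_Y(o,\exp_\phi(tW))^2\,d\mu=-2\langle V,W\rangle\ .
\]
Differentiation under the integral is allowed, since for $|t|\leq1$ the derivative of the integrand is dominated by $2(u+|W|)|W|$. If $E\subset A'$ is invariant, then $\one_EW$ is also an invariant section. Hence $\Pi(\one_EV)=0$.

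For $s\in S$, the translate of $V$ by $s$ takes the value $\exp^{-1}_{\phi(sx)}(\sigma(s,x)o)$ at the point $sx$. In non-positive curvature the inverse of the exponential map is $1$-Lipschitz, so this vector is within $L$ of $V(sx)$. By~\eqref{eq:poincare} we get $\|\one_EV\|\leq C_0\mu(E)^{1/2}$. Consequently $\int_Eu\,d\mu\leq C_0\mu(E)$ for every invariant set $E\subset A'$, as required.
\end{proof}

From now on, when $A\neq\emptyset$, the letters $\phi$, $g$ and $u$ refer to the metric given by Lemma~\ref{lem:first:moment}. We remove an invariant null set from $A$ so that~\eqref{eq:triangle} holds at every point of $A$, and we set $u=\infty$ outside $A$.

\section{Two technical lemmas}\label{sec:lemmas}

The first lemma says that few points have a good chance of reaching a set with small transfer without being strongly distorted. It also holds when $A$ is empty.

\begin{lem}\label{lem:mixing}
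There is a constant $C_1$, depending only on $n$, with the following property. Let $E\subset M$ be a Borel set with $\upI(\one_E)\leq1/10$ almost everywhere. Given $k\geq1$ and $a\geq0$, set
\[
Q(x)=m^k\{\gamma\in\Gamma\ :\ \gamma x\in E,\ \tau(\gamma,x)\leq a\}\ .
\]
Then
\[
\vol\{Q>1/5\}\leq C_1\,\lambda^{2k}\,e^{3n^2a}\,\vol(E)\ .
\]
\end{lem}

\begin{proof}
Let $\eta\in\upL^2(M\times H)$ be the indicator function of $E\times H_{a+1}$. For $h\in H_1$ we have $P^k\eta(x,h)\geq Q(x)$.

We claim that $\Pi\eta\leq1/10$ almost everywhere. Over $M\setminus A$ the invariant vector $\Pi\eta$ vanishes. Over $A$ we have $P^i\eta(x,h)\leq P^i\one_E(x)$ for all $i$. As $i\to\infty$, the two sides converge almost everywhere to $\Pi\eta(x,h)$ and to $\upI(\one_E)(x)$, and the claim follows.

Hence $P^k\eta-\Pi\eta\geq1/10$ almost everywhere on $\{Q>1/5\}\times H_1$. By~\eqref{eq:gap},
\[
\frac1{100}\,\vol\{Q>1/5\}\,\kappa(H_1)\leq\lambda^{2k}\,\vol(E)\,\kappa(H_{a+1})\ ,
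\]
and we conclude by~\eqref{eq:kappa}.
\end{proof}

The second lemma spreads a bound on the distortion from a point to a ball. Since the derivatives are only continuous, we group the steps of the random walk into blocks.

Fix an integer $j\geq1$. Let $t_1,t_2,\ldots$ be independent random elements of $\Gamma$ with law $m^j$. Put $w_0=e$ and $w_i=t_i\cdots t_1$, so that $w_i$ has law $m^{ji}$. We write $\bbP$ and $\bbE$ for probability and expectation, and we define
\[
\Sigma_\ell(x)=\sum_{i=1}^{\ell}\tau(t_i,w_{i-1}x)\ .
\]
Choose $\rho_j\in(0,1]$, smaller than the injectivity radius of $M$, such that
\[
|\tau(t,x)-\tau(t,y)|\leq1\qquad\text{whenever } t\in S^j \text{ and } d(x,y)\leq\rho_j\ .
\]

\begin{lem}\label{lem:ball}
If $\Sigma_\ell(x)+\ell\leq a$, then $\tau(w_\ell,y)\leq a$ for every $y\in B(x,\rho_je^{-a})$.
\end{lem}

\begin{proof}
We prove by induction on $i\leq\ell$ that $\tau(w_i,\cdot)\leq a$ on this ball. The case $i=0$ is clear. Assume the bound for all $k<i$, and let $y$ lie in the ball. Integrating along the geodesic from $x$ to $y$, we get $d(w_kx,w_ky)\leq\rho_j$ for $k<i$. Therefore
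\[
\tau(w_i,y)\leq\sum_{k=1}^i\tau(t_k,w_{k-1}y)\leq\Sigma_\ell(x)+\ell\leq a\ .\qedhere
\]
\end{proof}

\section{Drift of Zimmer's cocycles in $\GL(n,\R)$}\label{sec:drift}

\subsection{Definition of drift}

Let $\Gamma$ act on a standard Borel space $X$ with a stationary probability measure $\nu$, and let $\sigma\colon\Gamma\times X\to H$ be a bounded cocycle. Set
\[
b_k(\sigma)=\sum_{\gamma\in\Gamma}m^k(\gamma)\int_X|\sigma(\gamma,x)|\,d\nu(x)\ .
\]
The cocycle identity and stationarity show that this sequence is subadditive.

\begin{deft}\label{def:drift}
The \emph{drift} of $\sigma$ with respect to $\nu$ is $\dr(\sigma,\nu)=\lim_{k\to\infty}b_k(\sigma)/k$.
\end{deft}

This is a classical quantity. For the cocycle induced by a representation, it is the rate of escape of the image of the random walk in $Y$. For an ergodic stationary measure, it is the Euclidean norm of the vector of Lyapunov exponents.

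\begin{prop}\label{prop:cohomology}
Cohomologous bounded cocycles have the same drift. In particular, the drift vanishes if there is an equivariant map $X\to Y$.
\end{prop}

\begin{proof}
Suppose that $\sigma$ and $\sigma^f$ are bounded. There is $C>0$ such that, for all $k$ and all $\gamma\in S^k$, almost everywhere
\[
\big|\,|\sigma^f(\gamma,x)|-|\sigma(\gamma,x)|\,\big|\leq\min\{Ck,\ |f(x)|+|f(\gamma x)|\}\ .
\]
By stationarity $|b_k(\sigma^f)-b_k(\sigma)|/k\leq2\int_X\min\{C,|f|/k\}\,d\nu$, and this tends to zero. The second statement follows because cocycles with values in $\textup{O}(n)$ have zero drift.
\end{proof}

\subsection{A lower bound for the drift}

We return to the derivative cocycle. The next estimate is a version of the principle, going back to Virtser~\cite{virtser}, that a spectral gap forces exponential growth of random products.

\begin{prop}\label{prop:lower}
If $\upL^2(M\times H)$ has no non-zero invariant vector, then every stationary measure $\nu$ on $M$ satisfies $\dr(\sigma,\nu)\geq\log(1/\lambda)/(4n^2)$.
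\end{prop}

\begin{proof}
Fix $j$ and write $b_j=b_j(\sigma)$. By stationarity $\int\bbE\Sigma_\ell\,d\nu=\ell b_j$. Hence for each $\ell$ there is a point $x$ with $\bbE\Sigma_\ell(x)\leq\ell b_j$. Put $a=(2b_j+1)\ell$. By Markov's inequality, $\Sigma_\ell(x)+\ell\leq a$ with probability at least $1/2$.

Since $A$ is empty, Lemma~\ref{lem:mixing} applies to $E=M$, with $k=j\ell$. By Lemma~\ref{lem:ball} we have $Q\geq1/2$ on $B(x,\rho_je^{-a})$. Using~\eqref{eq:balls}, we obtain
\[
c_0\,\rho_j^n\,e^{-na}\leq C_1\,\lambda^{2j\ell}\,e^{3n^2a}\ .
\]
Take logarithms, divide by $\ell$ and let $\ell\to\infty$. This yields $2j\log(1/\lambda)\leq4n^2(2b_j+1)$. It remains to divide by $j$ and let $j\to\infty$.
\end{proof}

\subsection{Integrability of the invariant metric}

We first record a consequence of~\eqref{eq:triangle}. Let $p>0$ and $q=2(p+n)$. Since $J\geq e^{-n\tau}$, we have
\[
e^{p\tau(\gamma,x)}\leq e^{(p+n)\tau(\gamma,x)}J(\gamma,x)^{1/2}\leq\big(e^{qu(x)}\big)^{1/2}\big(e^{qu(\gamma x)}J(\gamma,x)\big)^{1/2}\ .
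\]
The Cauchy--Schwarz inequality and a change of variables give, for every Borel set $E\subset M$ and every $\gamma\in\Gamma$,
\begin{equation}\label{eq:sobolev}
\int_{E\cap\gamma^{-1}E}e^{p\tau(\gamma,x)}\,d\vol(x)\leq\int_Ee^{qu}\,d\vol\ .
\end{equation}

We will also use Morrey's inequality. Let $p>n$, and let $f$ be a Lipschitz function on a ball $B\subset M$ whose radius is at most half the injectivity radius. Then
\begin{equation}\label{eq:morrey}
|f(x)-f(y)|\leq C(M,p)\,\|\nabla f\|_{\upL^p(B)}\,d(x,y)^{1-n/p}\qquad(x,y\in B)\ .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
By assumption $A$ has positive volume. Fix $p>n$ and let $q=2(p+n)$. We must show that $e^{qu}$ is integrable on $M$. Since $u=\infty$ outside $A$, this includes the assertion that $A$ has full volume.

\medskip\noindent\emph{Step 1: choice of the constants.}
Put $b=200C_0+1$. It is essential that $b$ does not depend on the length $j$ of the blocks. Choose $j$ so large that
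\[
\lambda^{2j}e^{(3n^2+2n+q)b}<1\ .
\]
For $\ell\geq1$ set
\[
a=b\ell\ ,\qquad\rho=\tfrac12\rho_je^{-a}\ ,\qquad\vartheta=C_1\lambda^{2j\ell}e^{3n^2a}\ .
\]
Then $\vartheta e^{(2n+q)a}\to0$ as $\ell\to\infty$. By~\eqref{eq:balls} we can fix $\ell$ such that
\begin{equation}\label{eq:constants}
\vartheta e^{qa}\leq\tfrac12\qquad\text{and}\qquad\vartheta<\vol\,B(y,\rho e^{-a})\quad\text{for all } y\in M\ .
\end{equation}
We will apply Lemma~\ref{lem:mixing} with this value of $a$ and with $k=j\ell$. Its conclusion then reads $\vol\{Q>1/5\}\leq\vartheta\,\vol(E)$.

Consider the compact set $F$ and its open neighbourhood $U$ given by
\[
F=\{x\in M:\bbE\Sigma_\ell(x)\leq20C_0\ell\}\ ,\qquad U=\{y\in M:d(y,F)<\rho\}\ .
\]
By~\eqref{eq:triangle} we have $\tau(t_i,w_{i-1}x)\leq u(w_{i-1}x)+u(w_ix)$. So Lemma~\ref{lem:first:moment} gives $\upI(\bbE\Sigma_\ell)\leq2C_0\ell$, and therefore
\begin{equation}\label{eq:F}
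\upI(\one_{M\setminus F})\leq1/10\quad\text{almost everywhere}.
\end{equation}
In particular $F$ is not empty.

\medskip\noindent\emph{Step 2: every point of $U$ returns to $U$.}
We claim that
\begin{equation}\label{eq:return}
\bbP\big(w_\ell y\in U,\ \tau(w_\ell,y)\leq a\big)\geq7/10\qquad\text{for every } y\in U\ .
\end{equation}
Pick $x\in F$ with $d(x,y)<\rho$. By Markov's inequality, the event
\[
\mathcal E=\{\Sigma_\ell(x)\leq200C_0\ell\}
\]
has probability at least $9/10$. On this event Lemma~\ref{lem:ball} shows that $\tau(w_\ell,\cdot)\leq a$ on $B(x,2\rho)$, and hence on the smaller ball $B(y,\rho e^{-a})$.

By~\eqref{eq:F}, Lemma~\ref{lem:mixing} applies to $M\setminus F$. The resulting exceptional set has volume at most $\vartheta$, so by~\eqref{eq:constants} it does not cover $B(y,\rho e^{-a})$. Thus there is a point $y'$ in this ball such that
\[
\bbP\big(w_\ell y'\notin F,\ \tau(w_\ell,y')\leq a\big)\leq1/5\ .
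\]
It follows that, with probability at least $7/10$, the event $\mathcal E$ occurs and $w_\ell y'\in F$. In that case $d(w_\ell y,w_\ell y')\leq e^ad(y,y')<\rho$, so $w_\ell y\in U$. This proves~\eqref{eq:return}.

\medskip\noindent\emph{Step 3: integrability on $U$.}
For $t\geq10C_0$ let $E_t=U\cap\{u>t\}$. Lemma~\ref{lem:first:moment} gives $\upI(\one_{E_t})\leq1/10$. If $y\in E_{t+a}$ and $\tau(w_\ell,y)\leq a$, then $u(w_\ell y)>t$. This follows from~\eqref{eq:triangle} when $y\in A$, and from the invariance of $A$ otherwise. By~\eqref{eq:return}, the function $Q$ associated to $E_t$ is thus at least $7/10$ on $E_{t+a}$. Lemma~\ref{lem:mixing} and~\eqref{eq:constants} yield
\[
\vol(E_{t+a})\leq\vartheta\,\vol(E_t)\leq\tfrac12e^{-qa}\,\vol(E_t)\ .
\]
Iterating this inequality, we see that $U\setminus A$ is null and that
\[
N:=\int_Ue^{qu}\,d\vol\leq e^{10qC_0}+\sum_{i\geq0}e^{q(10C_0+(i+1)a)}\,2^{-i}e^{-iqa}<\infty\ .
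\]

\medskip\noindent\emph{Step 4: equicontinuity of the returns to $F$.}
We show that there is $\delta\in(0,\rho)$ such that
\begin{equation}\label{eq:equi}
x\in F,\quad y\in B(x,\delta),\quad\gamma\in\Gamma,\quad\gamma y\in F\qquad\Longrightarrow\qquad d(\gamma x,\gamma y)\leq\rho/2\ .
\end{equation}
Let $x\in F$, $y\in B(x,\rho)$ and $\gamma y\in F$. Consider the Lipschitz function
\[
f(z)=\min\{d(\gamma z,\gamma y),\rho\}\ .
\]
It satisfies $|\nabla f|\leq e^{\tau(\gamma,\cdot)}$ almost everywhere. It equals $\rho$ outside $\gamma^{-1}U$, so its gradient vanishes almost everywhere there. Since $B(x,\rho)\subset U$, inequality~\eqref{eq:sobolev} gives $\int_{B(x,\rho)}|\nabla f|^p\,d\vol\leq N$. As $f(y)=0$, we deduce from~\eqref{eq:morrey} that
\[
f(x)\leq C(M,p)\,N^{1/p}\,d(x,y)^{1-n/p}\ .
\]
The constants do not depend on $x$, $y$ and $\gamma$, so~\eqref{eq:equi} holds for $\delta$ small enough.

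\medskip\noindent\emph{Step 5: finitely many translates of $U$ cover $M$.}
Since $U\setminus A$ is null, $\mu$ gives positive mass to every non-empty open subset of $U$. By compactness there is $c>0$ such that $\mu(B(x,\delta))\geq c$ for all $x\in F$. Choose an integer $i$ with $\lambda^i<\frac9{10}\sqrt c$.

Let $x\in F$ and $\gamma\in\Gamma$, and put $D=\gamma B(x,\delta)$. Then $\mu(D)\geq c$. Applying~\eqref{eq:gap} in $\upL^2(A,\mu)$ and using~\eqref{eq:F}, we get
\[
\int_DP^i\one_F\,d\mu\geq\tfrac9{10}\,\mu(D)-\lambda^i\mu(D)^{1/2}>0\ .
\]
Hence there are $w\in S^i$ and $y\in B(x,\delta)$ such that $w\gamma y\in F$. By~\eqref{eq:equi}, the point $w\gamma x$ lies in the compact set $F'=\{z:d(z,F)\leq\rho/2\}\subset U$. As $S$ is symmetric, we have shown that $\Gamma F$ is contained in the compact set $Z=S^iF'$.

By~\eqref{eq:F}, the invariant set $\Gamma F$ contains almost every point of $A$. On the other hand, almost every point of $\Gamma U$ lies in $A$. So the open set $\Gamma U\setminus Z$ has zero volume, and it must be empty. Since $Z\subset\Gamma U$, the set $Z=\Gamma U$ is non-empty, open and compact. Because $M$ is connected, we get $M=Z=S^iU$. Finally,
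\[
\int_Me^{qu}\,d\vol\leq\sum_{w\in S^i}\int_Ue^{qu(wx)}J(w,x)\,d\vol(x)\leq|S|^i\,e^{(q+n)iL}\,N<\infty\ .\qedhere
\]
\end{proof}

\subsection{Drift rigidity for derivative cocycles}

To finish the proof we use two devices which are known in this context. The first is the H\"older case of the Hilbert--Smith conjecture, which was employed for the same purpose in~\cite{BDZ}.

\begin{teor}[Maleshich~\cite{maleshich}]\label{teor:HS}
Let a compact group act continuously and faithfully on a closed connected Riemannian $n$-manifold by $\alpha$-H\"older homeomorphisms, where $\alpha>n/(n+2)$. Then it is a Lie group.
\end{teor}

The second is interpolation between exponential convergence of averages and subexponential growth of derivatives, as in~\cite{FM:almost, BFH1}. We give this argument in full.

\begin{proof}[Proof of Theorem~\ref{teor:main}]
By Proposition~\ref{prop:lower} there is a non-zero invariant vector in $\upL^2(M\times H)$, so Proposition~\ref{prop:moments} applies. Inequality~\eqref{eq:sobolev} with $E=M$ then gives
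\begin{equation}\label{eq:Lp}
\sup_{\gamma\in\Gamma}\int_Me^{p\tau(\gamma,x)}\,d\vol(x)<\infty\qquad\text{for every } p>0\ .
\end{equation}

(1) Apply~\eqref{eq:morrey} to the functions $z\mapsto d(\gamma z,\gamma y)$. By~\eqref{eq:Lp}, for each $\alpha<1$ the elements of $\Gamma$ are $\alpha$-H\"older with a common constant. By the Arzel\`a--Ascoli theorem, the closure of the image of $\Gamma$ in $\Homeo(M)$ is a compact group of $\alpha$-H\"older homeomorphisms. It is a Lie group by Theorem~\ref{teor:HS}.

\medskip
(2) Let $r$ be finite and assume that the action is $C^{r+2}$. By a tensor we mean a symmetric $2$-tensor field, either covariant or contravariant. Norms and covariant derivatives are taken with respect to $g_0$, unless stated otherwise. Put $\Lambda_k=\max\{e^{\tau(\gamma,x)}:\gamma\in S^k,\ x\in M\}$.

A non-zero $C^1$ tensor $T$ has length at least $\|T\|_{C^0}/2$ on some ball of radius $\|T\|_{C^0}/(2\|T\|_{C^1})$. Hence, by~\eqref{eq:balls},
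\begin{equation}\label{eq:interp}
\|T\|_{C^0}\leq C\,\|T\|_{\upL^p}^{p/(p+n)}\,\|T\|_{C^1}^{n/(p+n)}\qquad(p\geq1)\ ,
\end{equation}
where $C$ depends on $M$ and $p$. Take $T=\gamma^*g_0$ with $\gamma\in S^k$. Its $\upL^p$ norm is bounded by~\eqref{eq:Lp}. Its $C^1$ norm grows at most exponentially in $k$, because each generator acts as a bounded operator on $C^1$ tensors. Since $p$ is arbitrary and $S^k$ is symmetric, we conclude that $\Lambda_k^{1/k}\to1$.

For $\gamma\in S^k$ and $0\leq i\leq r+1$, the chain rule and the Leibniz rule give
\[
\|\nabla^i(\gamma^*T)\|_{C^0}\leq\Lambda_k^{r+3}\|\nabla^iT\|_{C^0}+C(k)\sum_{i'<i}\|\nabla^{i'}T\|_{C^0}\ .
\]
Consider the equivalent norm $\sum_{i=0}^{r+1}\varepsilon^i\|\nabla^iT\|_{C^0}$ on $C^{r+1}$ tensors. If $\varepsilon=\varepsilon(k)$ is small enough, every element of $S^k$ has operator norm at most $2\Lambda_k^{r+3}$ for this norm. Since $(2\Lambda_k^{r+3})^{1/k}\to1$, it follows that for every $\beta>0$ there is $C_\beta$ with
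\begin{equation}\label{eq:subexp}
\|\gamma^*T\|_{C^{r+1}}\leq C_\beta\,e^{\beta k}\,\|T\|_{C^{r+1}}\qquad(k\geq0,\ \gamma\in S^k)\ .
\end{equation}

Now $\Gamma$ acts orthogonally on the Hilbert space of measurable tensors with norm $\|T\|_g^2=\int_M|T|_g^2\,d\vol_g$, where $g$ is the invariant measurable metric. The pointwise norms of $T$ for $g$ and $g_0$ differ by a factor at most $e^{2u}$, and the two volume densities by a factor at most $e^{nu}$. As $e^{(n+4)u}$ is integrable, we get
\[
\|T\|_{\upL^1}\leq C\|T\|_g\qquad\text{and}\qquad\|T\|_g\leq C\|T\|_{C^0}\ .
\]
Let $T$ be a smooth tensor and let $T_k=\sum_\gamma m^k(\gamma)\,\gamma^*T$. By~\eqref{eq:gap} and~\eqref{eq:subexp},
\[
\|T_{k+1}-T_k\|_{\upL^1}=O(\lambda^k)\ ,\qquad\|T_{k+1}-T_k\|_{C^{r+1}}=O(e^{\beta k})\quad\text{for every }\beta>0\ .
\]
Inequality~\eqref{eq:interp} with $p=1$ and the usual convexity inequality for $C^r$ norms show that $\|\cdot\|_{C^r}\leq C\|\cdot\|_{\upL^1}^{\theta}\|\cdot\|_{C^{r+1}}^{1-\theta}$, with $\theta=1/((n+1)(r+1))$. Taking $\beta$ small, we see that $T_k$ converges in $C^r$. Its limit agrees almost everywhere with $\Pi T$, so it is invariant.

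Apply this to $g_0$ and to the dual metric $\check g_0$, and call the averages $g_k$ and $\check g_k$. Their limits $g_\infty$ and $\check g_\infty$ are invariant positive semi-definite tensors of class $C^r$. For a vector $v$ and a covector $\omega$ at the same point, the Cauchy--Schwarz inequality gives $\omega(v)^2\leq g_k(v,v)\,\check g_k(\omega,\omega)$. This passes to the limit and shows that $g_\infty$ is positive definite.

If the action is smooth, the same sequence $g_k$ converges in $C^r$ for every $r$, and so $g_\infty$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:metric}]
The measure $\nu$ is stationary, and $\dr(\sigma,\nu)=0$ by Proposition~\ref{prop:cohomology}. So Theorem~\ref{teor:main} applies.
\end{proof}

\begin{oss}
Suppose that the generators are $e^\varepsilon$-Lipschitz for some Riemannian metric. Then every stationary measure has drift at most $\varepsilon\sqrt n$. Hence a smooth action with this property preserves a smooth metric as soon as $\varepsilon<\log(1/\lambda)/(4n^{5/2})$. This threshold depends on the manifold only through its dimension (compare with~\cite{FM:almost}).
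\end{oss}

\section{Vanishing drift and higher rank lattices}\label{sec:lattices}

Let $G$ and $\Gamma$ be as in Theorem~\ref{teor:zimmer}. The lattice $\Gamma$ has property (T). Replacing $G$ by a finite cover and $\Gamma$ by its preimage, we may assume that $G$ is the group of real points of a simply connected algebraic group. We need two consequences of superrigidity. The first is Zimmer's theorem, in the form given by Fisher and Margulis.

\begin{teor}[\cite{zimmer:libro, FM:cocycles}]\label{teor:csr}
Let $\Gamma$ act ergodically on a standard Borel probability space $X$, preserving the measure. Every bounded cocycle $\Gamma\times X\to\GL(n,\R)$ is cohomologous to one of the form $\pi(\gamma)c(\gamma,x)$. Here $\pi\colon G\to\GL(n,\R)$ is a continuous representation, and $c$ is a cocycle with values in a compact subgroup which centralizes $\pi(G)$.
\end{teor}

The second follows from Margulis' superrigidity and arithmeticity theorems. It is also the last ingredient in~\cite{BFH1}.

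\begin{teor}[\cite{margulis}]\label{teor:margulis}
Suppose that a lattice of $G$ has a homomorphism with dense image to a compact connected simple Lie group with Lie algebra $\mathfrak k$. Then $\mathfrak k\otimes\mathbb C$ is isomorphic to a simple factor of $\mathfrak g\otimes\mathbb C$.
\end{teor}

The next observation holds for any Kazhdan group, and will be used again in Section~\ref{sec:surfaces}.

\begin{lem}\label{lem:compact}
Let a Kazhdan group act on an $n$-manifold $M$, and suppose that the closure $K$ of its image in $\Homeo(M)$ is an infinite compact Lie group. Then there is a compact connected simple Lie group $K_1$ which has a homogeneous space of dimension between $1$ and $n$, and whose adjoint group contains a dense image of a finite index subgroup of the Kazhdan group.
\end{lem}

\begin{proof}
The preimage of the identity component $K^\circ$ has finite index, so it is a Kazhdan group, and its image is dense in $K^\circ$. Kazhdan groups have finite abelianization, so the non-trivial group $K^\circ$ is semisimple. Let $K_1$ be a connected simple normal subgroup of $K^\circ$. Then $K^\circ$ maps onto the adjoint group of $K_1$. Since $K_1$ acts faithfully, one of its orbits is not a point. This orbit is a topologically embedded homogeneous space of positive dimension, and its dimension is at most $n$ by invariance of domain.
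\end{proof}

\begin{proof}[Proof of Theorem~\ref{teor:zimmer}]
Choose an ergodic invariant probability measure $\nu$ on $M$, and apply Theorem~\ref{teor:csr} to the derivative cocycle over $(M,\nu)$. Since $\dim M<n(G)$, the representation $\pi$ is trivial. Compact subgroups of $H$ are conjugate into $\textup{O}(n)$, so there is an invariant measurable metric defined $\nu$-almost everywhere. Corollary~\ref{cor:metric} gives (1).

The same corollary shows that the closure of the image of $\Gamma$ is a compact Lie group. If this group is infinite, Lemma~\ref{lem:compact} and Theorem~\ref{teor:margulis} imply $\dim M\geq d(G)$. This proves (2).
\end{proof}

\section{Drift of Zimmer's cocycles in dimension two}\label{sec:surfaces}

We return to an arbitrary Kazhdan group $\Gamma$. Zimmer~\cite{zimmer:kazhdan} showed that its cocycles into $\textup{SL}(2,\R)$ over measure-preserving actions reduce to compact subgroups. We only need the following weaker fact, which is easily proved with the pullback formula of~\cite[Remark~4.8]{MS}.

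\begin{prop}\label{prop:two}
Let $\Gamma$ act on a standard Borel probability space $(X,\nu)$, preserving $\nu$. Then every bounded cocycle $\sigma\colon\Gamma\times X\to\GL(2,\R)$ has zero drift.
\end{prop}

\begin{proof}
For $n=2$ the space $Y$ is the product of a line and a rescaled hyperbolic plane, and $H$ preserves this splitting. Let $d_1$ be the sum of the distances in the two factors. It is $H$-invariant and satisfies $d_Y\leq d_1\leq\sqrt2\,d_Y$. The distances of the line and of the hyperbolic plane are kernels conditionally of negative type~\cite{BHV}. Hence so is
\[
\Psi(\gamma_0,\gamma_1)=\int_Xd_1\big(\sigma(\gamma_0^{-1},x)^{-1}o,\ \sigma(\gamma_1^{-1},x)^{-1}o\big)\,d\nu(x)\ .
\]
The cocycle identity and the invariance of $\nu$ show that $\Psi$ is invariant under left translations. By Delorme's theorem~\cite{BHV}, such a kernel on a Kazhdan group is bounded. Since $\int_X|\sigma(\gamma,x)|\,d\nu\leq\Psi(e,\gamma^{-1})$, the sequence $b_k(\sigma)$ is bounded, and the drift vanishes.
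\end{proof}

\begin{proof}[Proof of Theorem~\ref{teor:surfaces}]
By Proposition~\ref{prop:two} and Theorem~\ref{teor:main}, the closure of the image of $\Gamma$ in the homeomorphism group is a compact Lie group. Suppose that it is infinite, and let $K_1$ be given by Lemma~\ref{lem:compact}. This simple group acts isometrically and with finite kernel on a connected homogeneous space of dimension at most $2$. So $\dim K_1\leq3$, and the adjoint group of $K_1$ is $\SO(3)$.

Thus $\SO(3)$ contains a dense countable Kazhdan subgroup. Its preimage in $\textup{SU}(2)$ is an infinite countable Kazhdan subgroup of $\GL(2,\mathbb C)$. However, countable subgroups of $\GL(2,\mathbb C)$ have the Haagerup property~\cite{GHW}, and a discrete group with both the Haagerup property and property (T) is finite. This contradiction proves the theorem.
\end{proof}

\end{document}
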